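\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}

\begin{document}
\title{\bf Curvature and linearity of surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a closed surface bundle over a closed surface whose fundamental group is Gromov-hyperbolic and virtually special. The group is therefore linear over $\Z$, and its quasiconvex subgroups are separable. The monodromy is a convex cocompact closed surface subgroup of the mapping class group. The proof turns a motion of points on a surface, controlled by the right-angled pentagon group, into an improper action on a $3$-dimensional CAT(0) cube complex.
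\end{abstract}

\section{Introduction}

Teichm\"uller space is negatively curved only in part. Brock and Farb \cite{BF} showed that the Weil-Petersson metric on $\Teich(S)$ contains quasi-flats unless $S$ is one of a few simple surfaces. Coarse negative curvature must therefore be sought along subsets, such as the orbits of the {\em convex cocompact} subgroups of $\Mod(S)$ defined by Farb and Mosher. When $S$ is closed, $G<\Mod(S)$ is convex cocompact exactly when the extension
$$1\to\pi_1(S)\to\Gamma_G\to G\to 1$$
is Gromov-hyperbolic \cite{FM,Ham}.

For $G=\Z$ these extensions are the groups of fibered hyperbolic $3$-manifolds. By the work of Agol and Wise \cite{Agol} they are {\em virtually special}: a subgroup of finite index is the fundamental group of a compact special cube complex \cite{HW}. Two questions arise when the circle is replaced by a closed surface. Can the extension be hyperbolic \cite{FM,Kap}? Can it be virtually special, or even linear (compare \cite[Question 1.1]{Mj})? We answer both.

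\begin{theorem}\label{main}
There is a bundle $S\to E\to B$, with $S$ and $B$ closed orientable surfaces of genus at least $2$, such that $\pi_1(E)$ is Gromov-hyperbolic and is the fundamental group of a compact special cube complex.
\end{theorem}

\head{Earlier work.} Kent and Leininger \cite{KL2} constructed purely pseudo-Anosov closed surface subgroups of mapping class groups, and so atoroidal surface bundles over surfaces. Dowdall, Durham, Leininger, Russell and Sisto \cite{DDLRS} proved hierarchical hyperbolicity for a class of surface-by-surface groups. We know of no hyperbolic example in the literature. The closest result on cubulation is due to Mj, with an appendix by Manning, Mj and Sageev \cite{Mj}. It shows that $\Gamma_G$ is virtually special for certain {\em free} groups $G$. The obstacle, there and here, is that the fiber group is not quasiconvex. Splittings of the base thus give no quasiconvex hierarchy of the total space.

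\head{Negative curvature in Teichm\"uller space.} The monodromy of $E$ gives an equivariant hyperbolic plane in a Teichm\"uller space of higher rank.

\begin{cor}\label{teich}
The monodromy $\pi_1(B)\to\Mod(S)$ is injective with convex cocompact image. Its orbit maps to $\Teich(S)$ are quasi-isometric embeddings for both the Teichm\"uller and the Weil-Petersson metric.
\end{cor}

\head{Linearity and finite covers.} Specialness carries much of the virtual theory of hyperbolic $3$-manifolds over to $E$.

\begin{cor}\label{linear}
The group $\pi_1(E)$ embeds in a right-angled Artin group and in some $\mathrm{SL}_n(\Z)$. Its quasiconvex subgroups are separable and are virtual retracts. In particular, every essential loop in the fiber lifts to a rationally nontrivial homology class in some finite cover of $E$. Moreover, a subgroup of finite index in $\pi_1(E)$ maps onto $\Z$ with finitely generated kernel.
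\end{cor}

\head{A combinatorial model.} We deduce hyperbolicity and specialness together from one action.

\begin{theorem}\label{model}
There is an extension $1\to F\to\Gamma\to G\to1$, with $F$ a cocompact Fuchsian group and $G$ a closed orientable surface group of genus $5$, and a cocompact action of $\Gamma$ on a $3$-dimensional CAT(0) cube complex $Y$, such that:
\begin{enumerate}
\item each cell stabilizer maps with finite kernel onto a finitely generated subgroup of $G$;
\item $Y$ is Gromov-hyperbolic;
\item the fixed sets of the elements of $\Gamma-F$ have uniformly bounded diameter.
\end{enumerate}
\end{theorem}

As in the constructions of Atiyah and Kodaira \cite{At,Ko}, the monodromy comes from cone points that move on a fixed surface without colliding. Our points run along arcs of five colors. The walls of the right-angled pentagon tiling of $\HH^2$ also have five colors, and crossing a wall sends one point along each arc of that color. Arcs cross only when walls of their colors cannot, so no collisions occur.

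Each passage changes a square tiling of the fiber along some strips. We keep all of these tilings at once, in analogy with the layered triangulation of a mapping torus. The resulting complex has no large flats because most vertices of the tiling have valence $5$. The delicate step is to fill in the cone points without creating positive curvature. It requires a sign condition on the arcs, which we obtain by an equidistribution argument.

\head{Plan of the paper.} Section \ref{prelim} states the results we quote and fixes notation for the base. Section \ref{tracks} constructs the fiber and its arcs. In Section \ref{complex} we build $Y$ and check that it is CAT(0). Section \ref{hyp} bounds flats and fixed sets and completes the proofs. Some questions are collected in Section \ref{questions}.

\section{Preliminaries}\label{prelim}

\subsection{Cube complexes}

A simply connected cube complex is CAT(0) if and only if its vertex links are flag simplicial complexes \cite{BH}. The links of a convex subcomplex are full subcomplexes of the ambient links. A finite-dimensional CAT(0) cube complex that is not Gromov-hyperbolic contains, for every $n$, a grid $[0,n]^2$ whose $1$-skeleton is isometrically embedded \cite[Section 3]{Gen}. None of this requires local finiteness.

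We use two combination theorems. The first is stated in its sources for complexes of groups.

\begin{theorem}[Martin \cite{M1,M2}; see {\cite[Theorem 1.4]{M3}}]\label{martin}
Let $\Gamma$ act cocompactly on a Gromov-hyperbolic CAT(0) cube complex. Suppose that the cell stabilizers are hyperbolic, that the inclusions between stabilizers of incident cells are quasiconvex, and that the subsets with infinite pointwise stabilizer have uniformly bounded diameter. Then $\Gamma$ is hyperbolic and the cell stabilizers are quasiconvex in $\Gamma$.
\end{theorem}

\begin{theorem}[Groves--Manning {\cite[Theorem D]{GM}}]\label{gm}
A hyperbolic group that acts cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilizers is virtually special.
\end{theorem}

\subsection{The pentagon group}

A {\em color} is an element of $\Z/5$. The group
$$W=\langle s_a,\ a\in\Z/5\mid s_a^2,\ (s_as_{a+2})^2\rangle$$
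acts on $\HH^2$ as the reflection group of a right-angled pentagon. We identify chambers with elements of $W$. The wall between $x$ and $xs_a$ is an {\em $a$-wall}. Distinct walls with equal or consecutive colors are disjoint. The kernel $G$ of $W\to(\Z/2)^5$ is the group of a closed orientable surface of genus $5$.

An {\em $a$-region} is the closure of a component of the complement of the $a$-walls. For $b=a\pm1$ we define {\em $(a,b)$-regions} in the same way, using both colors. Each $(a,b)$-region is the intersection of an $a$-region and a $b$-region. An $a$-wall that meets a $b$-region lies in its interior.

Every $x\ne1$ has either one shorter neighbor $xs_a$, or two, of the form $xs_a$ and $xs_{a+2}$. A convex union of chambers has a unique shortest chamber, and each of its other chambers has a shorter neighbor in the union.

\begin{lem}\label{sep}
Two distinct $a$-walls are separated by a wall of color $a-1$ or $a+1$.
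\end{lem}

\begin{proof}
Take chambers $x,x'$ with sides on the two walls. If no wall of color $a\pm1$ separates the two walls, then none separates $x$ from $x'$. Then $x^{-1}x'$ is a word in $s_a,s_{a+2},s_{a-2}$, and it commutes with $s_a$. The reflections in the two walls are therefore equal.
\end{proof}

\section{Tracks on the fiber}\label{tracks}

The fiber comes from a second pentagon, with the complementary commutation relations. Let
$$V=\langle\sigma_a\mid\sigma_a^2,\ (\sigma_a\sigma_{a+1})^2\rangle$$
act on another hyperbolic plane $\widehat\HH$. We call its mirrors {\em lines} and shade its pentagons alternately black and white. The orientation-preserving subgroup $V^+$ is generated by the half-turns $\rho_a=\sigma_a\sigma_{a+1}$, with relations $\rho_a^2=\rho_1\rho_2\rho_3\rho_4\rho_5=1$.

For $N<V^+$ of finite index, $\Sigma=N\backslash\widehat\HH$ is a closed oriented surface tiled by pentagons. A vertex where the colors $a$ and $a+1$ meet has {\em type} $(a,a+1)$. It is a {\em crossing} if four pentagons meet there, and a {\em station} if two do. The points of $\widehat\HH$ above stations are the {\em $N$-stations}. We impose three conditions.

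\begin{itemize}
\item[(A)] Every line projects to an arc joining two stations of the same type.
\end{itemize}
Arcs of one color are embedded and disjoint, and exactly two arcs end at each station. So under (A) the arcs join up into closed curves, which we call {\em tracks}. The arcs of a track alternate between two consecutive colors.
\begin{itemize}
\item[(B)] Distinct $N$-stations never lie on the same pentagon, or on two pentagons that meet.
\item[(C)] The tracks can be co-oriented so that any pentagon containing a station of type $(a,a+1)$ lies on the positive side of its sides of colors $a-1$ and $a+2$.
\end{itemize}

\begin{prop}\label{exist}
Some subgroup $N<V^+$ of finite index satisfies (A), (B) and (C).
\end{prop}

\begin{proof}
We first satisfy (A). The permutations
\begin{gather*}
\rho_1=(38)(47),\qquad \rho_2=(13)(24)(57)(68),\qquad \rho_3=(15)(26),\\
\rho_4=(14)(23)(58)(67),\qquad \rho_5=(12)(56)
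\end{gather*}
have product $1$ and define a transitive action of $V^+$. Let $N_0$ be a point stabilizer and $\Sigma_0$ the quotient surface. The eight points are its black pentagons. Stations correspond to fixed points of the $\rho_a$, and images of lines of color $a$ correspond to orbits of $\langle\rho_{a-1},\rho_a\rangle$. These orbits are the following paths.
$$
\begin{array}{c|c|c}
\text{color}&\text{orbits}&\text{ends fixed by}\\ \hline
1&(1,2),\ (5,6)&\rho_1\\
1&(3,8),\ (4,7)&\rho_5\\
2&(1,3,8,6),\ (2,4,7,5)&\rho_1\\
3&(3,1,5,7),\ (4,2,6,8)&\rho_3\\
4&(3,2,6,7),\ (4,1,5,8)&\rho_3\\
5&(3,2,1,4),\ (7,6,5,8)&\rho_5
\end{array}
$$
So $N_0$ satisfies (A). By Riemann--Hurwitz, $\Sigma_0$ is a sphere. It has twelve stations, four of each of three types, and
$$N_0=\langle r_1,\dots,r_{12}\mid r_i^2,\ r_1\cdots r_{12}\rangle.$$

\head{Dihedral covers.} Let $\xi_1,\dots,\xi_{11}$ be variables and put $\xi_{12}=\xi_1-\xi_2+\dots+\xi_{11}$. The formulas $r_i(x)=2\xi_i-x$ define an affine action of $N_0$. The half-turn about an $N_0$-station $q$ acts as the reflection about an integral linear form $\xi(q)$, and $\xi(nq)=n\,\xi(q)$ for $n\in N_0$. If $q$ lies over the $i$th station, then $\xi(q)\equiv\xi_i \pmod 2$. Hence:
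\begin{equation}\label{indep}
\text{lifts of at most eleven distinct stations have linearly independent forms.}
\end{equation}
For a large prime $p$, choose $(\xi_1,\dots,\xi_{11})\in\mathbb F_p^{11}$ uniformly at random, and let $N<N_0$ be the stabilizer of $0\in\mathbb F_p$. The $N$-stations are the $N_0$-stations with $\xi(q)=0$. We show that (A) and (B) hold with probability tending to $1$, and (C) with probability bounded below.

\head{Condition (A).} Let $q_j$, $j\in\Z$, be the consecutive $N_0$-stations on a line. Then $\xi(q_j)=\xi(q_0)+ju$, where the form $u=\xi(q_1)-\xi(q_0)$ is nonzero by \eqref{indep}. Up to sign only finitely many forms $u$ occur. If none vanishes at our point, the $N$-stations on each line are the $q_j$ with $j$ in one residue class mod $p$. This gives (A).

\head{Condition (B).} There are finitely many $N_0$-orbits of pairs of distinct $N_0$-stations $q,q'$ on equal or meeting pentagons $\pi,\pi'$. It suffices to show that each form $\xi(q)-\xi(q')$ is nonzero. By \eqref{indep} we may assume that $q$ and $q'$ lie over the same station, of type $(a,a+1)$. Then $\pi\ne\pi'$.

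If $\pi$ and $\pi'$ share a side, the two pentagons at this station of $\Sigma_0$ share a third side. The corresponding fixed point of $\rho_a$ is then fixed by $\rho_{a-1}$, $\rho_{a+1}$ or $\rho_{a+1}\rho_{a+2}$. The table shows that this does not happen.

If they share only a vertex $v$, they have the same shade, and so the same image in $\Sigma_0$. Then $v$ is an $N_0$-station whose half-turn exchanges $q$ and $q'$. Its type differs from that of $q$, so $\xi(q')-\xi(q)=2(\xi(v)-\xi(q))$ is nonzero.

\head{Condition (C).} Co-orient the tracks of $\Sigma_0$ arbitrarily and pull back to $\widehat\HH$. Along a line, this co-orientation reverses at every $q_j$. Consecutive $N$-stations are $p$ segments apart, and $p$ is odd. So between them there is a constant co-orientation that agrees with the old one on the first and last segments. This co-orients the tracks of $\Sigma$.

Say that a station of type $(a,a+1)$ {\em faces} the sides of colors $a-1$ and $a+2$ of its black pentagon. It is enough to check (C) for these sides, since the corresponding sides of the white pentagon continue them through a crossing. In $\Sigma_0$ there are $24$ pairs consisting of a station and a side that it faces. Lift the $i$th pair to a station $t_i$ and a side contained in a segment $[q_0,q_1]$ of a line, and set
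$$y_i=\frac{\xi(t_i)-\xi(q_0)}{\xi(q_1)-\xi(q_0)}.$$
Represent its value in $\{1,\dots,p\}$. If $nt_i$ is an $N$-station, with $n\in N_0$, then $nq_j$ is an $N$-station exactly when $j\equiv y_i \pmod p$. The old and new co-orientations thus agree on $n[q_0,q_1]$ exactly when $y_i$ is odd. So (C) holds if the $y_i$ have certain prescribed parities.

A nonzero residue $y$ has even representative exactly when the residue $y/2$ has a representative in $(0,p/2)$. It therefore suffices to show that the residues $y_i/2$, divided by $p$, equidistribute in $(\mathbb R/\Z)^{24}$ as $p\to\infty$.

We claim that $R=\sum k_iy_i$ is a nonconstant rational function for every nonzero $k\in\Z^{24}$. Choose the lifts so that pairs on the same arc use the same $q_0$ and $q_1$, and arcs with the same ends use the same $q_0$. Let $u$ be the denominator of a term with $k_i\neq0$. Reducing mod $2$, we see that denominators proportional to $u$ come only from arcs with the same two ends.

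The stations facing these arcs are distinct, since a station faces two sides whose colors are neither equal nor consecutive. They differ in type from the two ends, so there are at most eight of them. By \eqref{indep}, their numerators and $u$ are linearly independent. Hence $R$ has a pole along $u=0$, which proves the claim.

For large $p$, the function $R$ is then nonconstant, of bounded degree, on all but a proportion $O(1/p)$ of the lines of $\mathbb F_p^{11}$ in a fixed generic direction. For such a function of one variable, the sum of a nontrivial additive character over its values is $O(\sqrt p)$ by Weil's bound \cite{Weil,Bom}. Weyl's criterion now gives the equidistribution.
\end{proof}

Fix $N$ as in the proposition. Let $Q$ be the square tiling of $\Sigma$ dual to the union of the tracks. It has a vertex for each pentagon, a square for each crossing, and an edge for each segment of track between consecutive crossings. A {\em station edge} is dual to a segment that contains a station. The other edges are {\em ordinary}, and each has one color.

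The co-orientation gives each edge a positive and a negative end. The ends of station edges have valence $4$, and all other vertices have valence $5$. Conditions (B) and (C) give:
\begin{itemize}
\item[(Q1)] No ordinary edge has two ends of valence $4$.
\item[(Q2)] Every square has a side with both ends of valence $5$. The side opposite a station edge is always such a side.
\item[(Q3)] If an edge $\epsilon$ is consecutive to a station edge at a vertex $v$, then $\epsilon$ is ordinary and $v$ is its positive end.
\end{itemize}
In particular $\chi(\Sigma)<0$.

\section{The cube complex}\label{complex}

\head{Moving the slits.} At the chamber $1\in W$, declare the stations of each track to be alternately {\em occupied} and {\em vacant}. On crossing an $a$-wall, exchange these two states on every track that has $a$ as one of its colors. This assigns states to each chamber $x$, depending only on $x$ mod $G$. Every arc always has exactly one occupied end.

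Let $Q_x$ be $Q$ slit open along its occupied station edges. At an occupied station with colors $a,b$ there are now two edges with the same endpoints. We call them $e^a$, on the side of the $a$-arc, and $e^b$, on the side of the $b$-arc. At a vacant station a single edge serves both sides.

Let $Q_x^a\subset Q_x$ be obtained by deleting the open squares crossed by $a$-arcs, the open ordinary edges of color $a$, and the open edges $e^a$. The complex $Q_x$ collapses onto $Q_x^a$: begin at each free edge $e^a$ and follow its arc. One edge remains at each end of each $a$-arc, so there is a natural identification $Q_x^a=Q_{xs_a}^a$.

Let $Z$ be the square complex obtained from $\bigsqcup_{x\in W}Q_x$ by all these identifications. It projects to $Q$, and $G$ acts on it over $Q$. The {\em support} of a cell of $Z$ is the union of the chambers $x$ for which it comes from $Q_x$. The cells can be read off from the definition.

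\begin{itemize}
\item There is one vertex over each vertex of $Q$.
\item The edges over an ordinary edge of color $a$ correspond to the $a$-regions, which are their supports.
\item The squares over a square with colors $a,b$ correspond to the $(a,b)$-regions, which are their supports.
\item For a station with colors $a,b$, take the tree dual to the walls of these two colors. Its vertices, the $(a,b)$-regions, are alternately occupied and vacant. Split each occupied vertex $P$ into two vertices $e^a(P)$ and $e^b(P)$. Attach the $b$-walls of $P$ to $e^a(P)$ and the $a$-walls to $e^b(P)$. The edges of $Z$ over the station edge correspond to the components of the resulting forest.
\end{itemize}
In the last case each component projects injectively onto a subtree. Thus all supports are convex, and each $Q_x$ embeds in $Z$.

\begin{lem}\label{he}
The inclusion $Q_1\to Z$ is a homotopy equivalence.
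\end{lem}

\begin{proof}
Add the $Q_x$ in order of the length of $x$. A cell first appears at the shortest chamber of its support. If $xs_a$ is the only shorter neighbor of $x$, the new cells are those of $Q_x-Q_x^a$, and they collapse away. If both $xs_a$ and $xs_{a+2}$ are shorter, nothing is new, because $Q_x=Q_x^a\cup Q_x^{a+2}$.
\end{proof}

\head{Holes and tubes.} A {\em hole} is a loop of two edges in $Z$, of one of two kinds.
\begin{itemize}
\item An ordinary edge of color $a$ and an $a$-wall $H$ give an {\em ordinary hole}. Its edges correspond to the two $a$-regions adjacent to $H$.
\item A station and a region $P$ on which it is occupied give a {\em station hole}, with edges $e^a(P)$ and $e^b(P)$.
\end{itemize}

Now take a square of $Q$ crossed by an $a$-arc, and an $a$-wall $H$. Two squares over it have supports adjacent to $H$. They share their two sides parallel to the arc, which we call {\em side edges}. So they form an annulus, whose boundary consists of two holes. We call this annulus a {\em tube}.

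Let $\T$ be the graph whose vertices are the holes and whose edges are the tubes. An ordinary hole has valence $2$ in $\T$. A station hole has one tube for each wall of its region $P$. If we suppress the ordinary holes, each component of $\T$ therefore covers the tree dual to the walls of two colors. Hence each component is a tree, and it contains exactly one slit of $Q_1$. The tubes define a map $S^1\times\T\to Z$.

\head{Filling the holes.} Let $F$ be the quotient of $\pi_1(Z)$ by the fifth powers of the holes. By Lemma \ref{he}, it is the orbifold group of $\Sigma$ with one cone point of order $5$ for each slit of $Q_1$. So $F$ is a cocompact Fuchsian group in which each hole has order $5$.

Let $Y^\circ\to Z$ be the cover with deck group $F$. Let $\Gamma$ be the group of all lifts to $Y^\circ$ of elements of $G$. We obtain
$$1\to F\to\Gamma\to G\to1.$$

The pullback of $S^1\times\T$ to $Y^\circ$ is a disjoint union of products of a $10$-cycle with a tree. The vertices of each $10$-cycle are alternately positive and negative ends. Let $D$ be the disk made of five squares around a {\em center}. Identify $\partial D$ with the $10$-cycle so that the five {\em radial} edges of $D$ end at the {\em positive} vertices.

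Attach $D\times(\text{tree})$ along each of these products, and call the result $Y$. It is a simply connected cube complex of dimension $3$, and the action of $\Gamma$ extends to it. An edge joining two centers is called {\em central}.

\begin{lem}\label{stab}
The action of $\Gamma$ on $Y$ is cocompact. Each cell stabilizer maps with finite kernel onto a finitely generated subgroup of $G$.
\end{lem}

\begin{proof}
The group $G$ has finitely many orbits of pairs consisting of a cell of $Z$ and a chamber in its support. So it has finitely many orbits of cells. Each stabilizer acts cocompactly on a convex support, and is thus finitely generated. The same holds for holes and tubes, whose stabilizers are those of walls or regions. Finally, the cell stabilizers in $F$ have order $1$ or $5$.
\end{proof}

\head{Links.} The link of a center is the join of a $5$-cycle of radial edges with a discrete set of central edges.

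Consider a vertex of $Y^\circ$ over a vertex $v$ of $Q$. Let $\epsilon_1,\dots,\epsilon_k$ be the edges at $v$ in cyclic order, so that $k$ is $4$ or $5$. The vertices of the link fall into $k$ {\em layers}. Layer $i$ has one {\em plain} vertex for each edge of $Z$ over $\epsilon_i$.

Each hole over $\epsilon_i$ joins two plain vertices. It does so by an edge if $v$ is the negative end of $\epsilon_i$, and by a path of length two through a {\em radial} vertex if $v$ is the positive end. By the description of the cells of $Z$, each layer is a tree.

All other simplices lie in two consecutive layers. A square of $Z$ joins two plain vertices. A tube gives the cone from its side edge over the edge or path of its hole.

\begin{lem}\label{local}
Fix a corner of a square of $Q$, and consider the two layers that meet there.
\begin{enumerate}
\item Two plain vertices are joined by at most one square.
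\item An ordinary hole has exactly one tube over this square. Distinct tubes of a station hole over this square have distinct side edges.
\item Suppose a plain vertex $f$ of an ordinary layer is adjacent to both plain vertices of a hole $h$ in the other layer. Then $f$ is the side edge of a tube at $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose both layers are ordinary. A square is then the intersection of the regions of two adjacent sides, which gives (1). Statement (2) holds by definition. In (3), the region $f$ meets both sides of the wall of $h$, and so contains that wall.

Suppose instead that one layer lies over a station with colors $a,b$, and that the square is on the side of the $a$-arc. The other layer is then ordinary, and its color $c$ is the neighbor of $a$ other than $b$. The station edge on the side of the $a$-arc is constant on each $a$-region $U$. Call it $e(U)$.

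For (1) we must show that distinct $a$-regions $U,U'$ with $e(U)=e(U')$ cannot meet the same $c$-region. A minimal gallery from $U$ to $U'$ stays in the support of this edge and crosses an $a$-wall. Let $P$ be the occupied region adjacent to that wall. Our edge is $e^b(P)$, whereas the edge on the side of the $a$-arc over $P$ is $e^a(P)$. So $P$ lies in neither $U$ nor $U'$.

The gallery therefore enters and leaves $P$, and it does so through two $a$-walls. No $b$-wall separates these, so by Lemma \ref{sep} a $c$-wall does. This wall separates $U$ from $U'$.

For (2), the tubes at the hole of $P$ correspond to the $a$-walls of $P$. As just noted, these lie in distinct $c$-regions.

For (3), let $h$ be the hole of $P$. The region $f$ contains chambers $x,x'$ over which the edges on the side of the $a$-arc are $e^a(P)$ and $e^b(P)$ respectively. Then $x$ lies in $P$ or beyond a $b$-wall of $P$, while $x'$ lies beyond an $a$-wall $H$ of $P$. So $f$ contains $H$, and $H$ gives the required tube.
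\end{proof}

\begin{prop}\label{cat}
The complex $Y$ is CAT(0).
\end{prop}

\begin{proof}
Links of centers are flag. The other links are simplicial by Lemma \ref{local}(1) and (2). Since $k\ge4$ and the layers are trees, a clique lies in two consecutive layers and has at most two vertices in each.

Consider an edge in one layer, belonging to a hole $h$, and a vertex $y$ of a neighboring layer adjacent to both its ends. We claim that $y$ is the side edge of a tube at $h$, so that the triangle is filled. This is immediate if one of the ends is radial.

Otherwise $v$ is the negative end of $h$, and by (Q3) the layer of $y$ is ordinary. By Lemma \ref{local}(2), a radial vertex of an ordinary layer has only one neighbor in the layer of $h$. So $y$ is plain, and Lemma \ref{local}(3) proves the claim.

Finally, suppose a clique has two vertices in each layer. By the claim, the two in the second layer are side edges of tubes at one hole of the first. This must be a station hole. By (Q3), $v$ is then the positive end for the second layer, so no two of its plain vertices are adjacent. This is a contradiction.
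\end{proof}

\section{Flats and fixed sets}\label{hyp}

Call a vertex of $Y^\circ$ {\em regular} if it lies over a vertex of valence $5$. Its layers are all ordinary and are indexed by the colors. In an ordinary layer we identify plain vertices with regions and radial vertices with walls. Two vertices of consecutive ordinary layers are adjacent when they are overlapping regions, or a wall and a region containing it.

\begin{lem}\label{five}
The following hold in the link of a vertex of $Y^\circ$.
\begin{enumerate}
\item Two distinct plain vertices of an ordinary layer have at most one common plain neighbor in a given adjacent ordinary layer. At a regular vertex, if they have one in both adjacent layers, then they belong to a hole.
\item At a regular vertex, let $f_1,f_2$ be the side edges of the two tubes at a hole $h$. Every common neighbor of $f_1$ and $f_2$ is a plain or radial vertex of $h$.
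\item At a regular vertex, let $efy$ and $efy'$ be distinct triangles, where $ef$ comes from a square of $Z$. The only common neighbors of $y$ and $y'$ are $e$ and $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An $(a\pm1)$-region that overlaps two $a$-regions contains every $a$-wall separating them. So it is unique of its color. If both colors occur, Lemma \ref{sep} shows that only one $a$-wall separates the two regions.

(2) Let $H$ be the wall of $h$, of color $a$. By Lemma \ref{sep}, it is the only $a$-wall in $f_1\cap f_2$. As there are five layers, a common neighbor lies in layer $a$. If it is a wall, it equals $H$. If it is a region not bounded by $H$, then its boundary wall facing $H$ lies in $f_1\cap f_2$, which is impossible.

(3) The two triangles come from distinct walls $H,H'$ of the region $e\cap f$. Say that a region or wall is {\em beyond} $H$ if it lies in the closed half-plane bounded by $H$ that does not contain $e\cap f$. Nothing is beyond both $H$ and $H'$.

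If $H$ has color $a$, then $y$ is either $H$ or the $a$-region just beyond it. So a neighbor of $y$ other than $e,f$ is either beyond $H$ or is an $(a\pm1)$-region containing $H$. The same applies to $y'$ and $H'$.

Suppose $u\ne e,f$ is a common neighbor. By symmetry we may assume that $u$ is an $(a\pm1)$-region containing $H$. Name the vertices so that $e$ has color $a$. Then $f$ also contains $H$, so $u$ and $f$ have the colors $a-1$ and $a+1$ in some order. These two layers are not adjacent, so $y'$ and $H'$ have color $a$. As $u$ is not beyond $H'$, it contains $H'$. Now $H$ and $H'$ both lie in $u\cap f$, contrary to Lemma \ref{sep}.
\end{proof}

\begin{prop}\label{noflat}
The complex $Y$ is Gromov-hyperbolic.
\end{prop}

\begin{proof}
Otherwise $Y$ contains an isometric grid $[0,n]^2$ with $n$ as large as we like. Its convex hull is a product $I\times J$ of two combinatorial intervals of diameter $n$. Since $\dim Y=3$, one of them, say $I$, is a path.

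\head{Step 1: No edge parallel to $I$ is central.} At a center, every radial edge is adjacent in the link to every central edge. Consecutive edges of a copy of $I$ are not adjacent. So a copy of $I$ with one central edge is entirely central, and it is a geodesic in a component of $\T$.

If $n$ is large, this geodesic passes through a hole $h$ next to a station hole. By (Q2), all boundary vertices of the copy of $D$ at $h$ are regular. Consider the copy of $J$ through the center of this disk. At the center, the two edges parallel to $I$ run along the tubes at $h$.

At any vertex of $D$ where this is so, all the edges of $J$ lie in $D$. This is clear at the center and follows from Lemma \ref{five}(2) elsewhere. At the other ends of those edges, the edges parallel to $I$ again run along the tubes. By induction this copy of $J$ lies in $D$, which has diameter $4$. This is a contradiction.

\head{Step 2: We may assume that $J$ is a path.} Let $\beta$ be a square of $J$. Every cube of $Y$ is the product of a square of $D$ and an edge of $\T$. By Step 1, in a cube of $I\times\beta$ the $\T$-direction belongs to $\beta$. So one of the two faces of this cube parallel to $\beta$ lies in $Y^\circ$.

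Hence some copy of $\beta$ lies in $Y^\circ$ and is a face of two cubes of $I\times\beta$. By (Q2) it has a side with two regular ends. By Lemma \ref{five}(3), the only edges of $J$ at these ends are those of $\beta$. This side is therefore a half-space of $J$, and so contains an endpoint of the interval $J$.

Thus every square of $J$ contains an endpoint. Removing two edges from each end of a geodesic between the endpoints leaves a convex path. We replace $J$ by this path.

\head{Step 3: There is no large convex grid.} Step 1 now applies to both factors, so the grid has no central edge. The four edges at an interior vertex form an induced $4$-cycle in the link. A $5$-cycle contains none, so no interior vertex is a center. After trimming its boundary, we may assume that the grid lies in $Y^\circ$.

Project the grid to $Q$. Call a grid line a {\em fold} if the squares on its two sides project to the same side of its image. At any vertex of the line, this says that the two transverse edges lie in the same layer. So the condition holds either along the whole line or nowhere on it.

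At a regular vertex, the layers of the four edges form a closed walk of length $4$ in a $5$-cycle. Hence two opposite edges $e,e'$ lie in one layer. By Lemma \ref{five}(1), the other two lie in different layers, and $e,e'$ belong to a hole. They are not adjacent in the link, so the vertex is their positive end. We have shown:
\begin{itemize}
\item[($*$)] Exactly one of the two lines through a regular interior vertex is a fold. The vertex is the positive end of the edges transverse to this fold.
\end{itemize}

By (Q2) there is a regular vertex $v$ near the middle of the grid. Say its fold is horizontal. Let $w$ be the vertex above $v$, and let $v',w'$ be their neighbors to the right. Then $w$ is the negative end of $vw$, and $w'$ is the negative end of $v'w'$.

The vertical line through $w$ is not a fold, so ($*$) shows that $w$ is not regular. By (Q3) the edge $ww'$ is ordinary, so $w'$ is regular by (Q1). By ($*$), the fold through $w'$ is vertical.

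Both lines through $v'$ are now folds, so the four edges at $v'$ lie in two layers. These layers are ordinary, since $v$ and $w'$ are regular. This contradicts Lemma \ref{five}(1).
\end{proof}

\begin{prop}\label{acyl}
The fixed sets in $Y$ of the elements of $\Gamma-F$ have uniformly bounded diameter.
\end{prop}

\begin{proof}
Let $\gamma\in\Gamma$ have image $g\neq1$ in $G$. Let $\ell\subset\HH^2$ be the axis of $g$, and let $K\subset Z$ be the subcomplex fixed by $g$. The support of a cell of $K$ is closed, convex and $g$-invariant, so it contains $\ell$.

The supports of two distinct edges over one edge of $Q$ meet only if the two edges form a hole. They then meet in the wall or region of that hole. So $K$ has at most one edge over each edge of $Q$, except where it has a hole.

Let $C$ be the set of colors of the walls that $\ell$ crosses transversally. Each of these colors is crossed infinitely often, so by Lemma \ref{sep} each has a neighbor in $C$. The complement $M$ of $C$ therefore consists of at most three consecutive colors. An ordinary edge of $K$ has its color in $M$.

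Suppose $K$ has an edge over a station whose colors $a,b$ both lie in $C$. Its support contains $\ell$, so $\ell$ enters and leaves each occupied region through walls of the same color. Thus $\ell$ crosses two $a$-walls that no $b$-wall separates, and two $b$-walls that no $a$-wall separates. By Lemma \ref{sep}, the other neighbors of $a$ and $b$ lie in $C$. So such an edge occurs only when $|M|\le1$.

We can now list the components of $K$.

\head{Case $|M|\le1$.} There are no squares or holes in $K$. At each vertex there is at most one ordinary edge and at most one station edge of $K$. By (Q1), each component is a path of length at most $3$.

\head{Case $M=\{a,a+1\}$.} Each vertex of $Q$ lies on exactly one square or station edge of type $(a,a+1)$. Each edge of $Q$ with a color in $M$ belongs to one of these cells. The axis lies in the interior of one $(a,a+1)$-region. So each component of $K$ is a square, an edge or a station hole.

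\head{Case $M=\{a-1,a,a+1\}$.} The axis crosses only walls of colors $a\pm2$. It thus stays at bounded distance from an $a$-wall $H$, and equals $H$. Each pentagon of $\Sigma$ has exactly one side of color $a$, so the closed strips of squares along the $a$-arcs are embedded and disjoint. They contain every vertex of $Q$ and every edge with a color in $M$. Over each strip, $K$ is the annulus formed by the tubes of $H$.

\medskip
In all cases a component of $K$ has a bounded number of cells, and its fundamental group is trivial or generated by a hole. Its lifts to $Y^\circ$ have degree at most $5$. The fixed set of $\gamma$ is connected. So it lies in one such lift, together with the pieces of $D\times\T$ attached along the holes and tubes of that lift. This bounds its diameter.
\end{proof}

Theorem \ref{model} follows from Lemma \ref{stab} and Propositions \ref{cat}, \ref{noflat} and \ref{acyl}.

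\begin{proof}[Proof of Theorem \ref{main}]
Finitely generated subgroups of $G$ are quasiconvex, and are free groups or closed surface groups. So the cell stabilizers of $Y$ are hyperbolic, and the inclusions between them are quasiconvex. Each is isomorphic to a finitely generated subgroup of $G$, or is an extension of a finitely generated free group with finite kernel. In either case it is virtually special.

An infinite pointwise stabilizer contains an element of $\Gamma-F$, so Theorem \ref{martin} applies. Hence $\Gamma$ is hyperbolic, with quasiconvex cell stabilizers. By Theorem \ref{gm}, a subgroup $\Gamma_0$ of finite index is the fundamental group of a compact special cube complex.

Since $\Gamma_0$ is torsion-free, $\Gamma_0\cap F$ and the image of $\Gamma_0$ in $G$ are the groups of closed orientable hyperbolic surfaces $S$ and $B$. Passing to index two if necessary, we may assume that the outer action of $\pi_1(B)$ preserves the orientation of $S$. This action is the monodromy of a bundle $S\to E\to B$ \cite{EE}. As $\pi_1(S)$ has trivial center, the outer action determines the extension. Thus $\pi_1(E)\cong\Gamma_0$.
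\end{proof}

\begin{proof}[Proof of Corollary \ref{teich}]
A hyperbolic extension has monodromy with finite kernel and convex cocompact image \cite{FM}. The kernel is trivial because $\pi_1(B)$ is torsion-free. The orbit map to the curve complex is then a quasi-isometric embedding \cite{KL1,Ham}. It factors coarsely through $\Teich(S)$, and the shortest-curve map is coarsely Lipschitz for both metrics \cite{MM,Brock}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
The embeddings, separability and virtual retractions hold for all hyperbolic compact special groups \cite{HW}. The statement about loops follows by retracting onto a cyclic subgroup. Special groups are virtually RFRS \cite{Agol2}, and the first $L^2$-Betti number of a surface-by-surface group vanishes \cite{Luck}. The last assertion is then Kielak's theorem \cite{Kie}.
\end{proof}

\section{Questions}\label{questions}

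Our argument produces particular bundles, and it gives no useful bound on their genera.

\begin{quest}
For which $g$ is there a genus $g$ surface bundle over a closed surface with hyperbolic, virtually special fundamental group? Can such a bundle have nonzero signature?
\end{quest}

The proof of Proposition \ref{acyl} depends on the base being two-dimensional, so we cannot repeat the construction over $E$.

\begin{quest}
Does every virtually special hyperbolic group have a subgroup of finite index that admits a hyperbolic, virtually special extension with closed surface kernel?
\end{quest}

A positive answer would give iterated surface bundles with hyperbolic fundamental group in every even dimension.

\begin{thebibliography}{99}\small
\bibitem{Agol} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, {\em Doc. Math.} 18 (2013).
\bibitem{Agol2} I. Agol, Criteria for virtual fibering, {\em J. Topol.} 1 (2008).
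\bibitem{At} M. Atiyah, The signature of fibre-bundles, in {\em Global Analysis}, Univ. of Tokyo Press, 1969.
\bibitem{Bom} E. Bombieri, On exponential sums in finite fields, {\em Amer. J. Math.} 88 (1966).
\bibitem{BH} M. Bridson and A. Haefliger, {\em Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Brock} J. Brock, The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores, {\em J. Amer. Math. Soc.} 16 (2003).
\bibitem{BF} J. Brock and B. Farb, Curvature and rank of Teichm\"uller space, {\em Amer. J. Math.} 128 (2006).
\bibitem{DDLRS} S. Dowdall, M. Durham, C. Leininger, J. Russell and A. Sisto, Hierarchically hyperbolic surface-by-surface groups, arXiv:2609.40240.
\bibitem{EE} C. Earle and J. Eells, A fibre bundle description of Teichm\"uller theory, {\em J. Differential Geom.} 3 (1969).
\bibitem{FM} B. Farb and L. Mosher, Convex cocompact subgroups of mapping class groups, {\em Geom. Topol.} 6 (2002).
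\bibitem{Gen} A. Genevois, Hyperbolicities in CAT(0) cube complexes, {\em Enseign. Math.} 65 (2019).
\bibitem{GM} D. Groves and J. Manning, Hyperbolic groups acting improperly, {\em Geom. Topol.} 27 (2023).
\bibitem{HW} F. Haglund and D. Wise, Special cube complexes, {\em Geom. Funct. Anal.} 17 (2008).
\bibitem{Ham} U. Hamenst\"adt, Word hyperbolic extensions of surface groups, preprint, 2005.
\bibitem{Kap} M. Kapovich, On normal subgroups in the fundamental groups of complex surfaces, preprint, 1998.
\bibitem{KL1} A. Kent and C. Leininger, Shadows of mapping class groups: capturing convex cocompactness, {\em Geom. Funct. Anal.} 18 (2008).
\bibitem{KL2} A. Kent and C. Leininger, Atoroidal surface bundles, arXiv:2405.12067.
\bibitem{Kie} D. Kielak, Residually finite rationally solvable groups and virtual fibring, {\em J. Amer. Math. Soc.} 33 (2020).
\bibitem{Ko} K. Kodaira, A certain type of irregular algebraic surfaces, {\em J. Analyse Math.} 19 (1967).
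\bibitem{Luck} W. L\"uck, $L^2$-Betti numbers of mapping tori and groups, {\em Topology} 33 (1994).
\bibitem{M1} A. Martin, Non-positively curved complexes of groups and boundaries, {\em Geom. Topol.} 18 (2014).
\bibitem{M2} A. Martin, Combination of universal spaces for proper actions, {\em J. Homotopy Relat. Struct.} 10 (2015).
\bibitem{M3} A. Martin, Complexes of groups and geometric small cancellation over graphs of groups, arXiv:1306.6847.
\bibitem{MM} H. Masur and Y. Minsky, Geometry of the complex of curves I: hyperbolicity, {\em Invent. Math.} 138 (1999).
\bibitem{Mj} M. Mj, Cubulating surface-by-free groups, with an appendix by J. Manning, M. Mj and M. Sageev, arXiv:1908.03545.
\bibitem{Weil} A. Weil, On some exponential sums, {\em Proc. Nat. Acad. Sci. USA} 34 (1948).
\end{thebibliography}

\end{document}
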